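\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\diag}{diag}

\title{Exact Lyapunov Spectrum and Localisation Length for Gaussian Block Band Matrices in the Three Wigner--Dyson Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
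To determine the localisation length of one-dimensional random band matrices, we study the block tridiagonal Hermitian operator whose $N\times N$ blocks have independent real, complex or quaternion Gaussian entries of equal variance. Its transfer matrix recursion is reduced to a single ratio of matrices with an explicit stationary law. This gives every Lyapunov exponent, at every energy and every finite $N$, in terms of the partition function of a log-gas of Bures type. For large $N$, we prove that the smallest positive exponents are asymptotically equally spaced and that the localisation length is asymptotic to $\beta(4-\tau^2)N^2/3$ at each rescaled energy $\tau$ in the bulk. The prediction of the physics literature is thus established with its constant and its dependence on the Dyson index $\beta$.
\end{abstract}

\section{Introduction}

Anderson showed in 1958 \cite{And} that disorder can confine a quantum particle. In a wire this happens at any disorder strength, and the quantity of interest is the length over which the wave functions decay. This \textit{localisation length} is the inverse of the smallest positive Lyapunov exponent of a product of random transfer matrices.

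Random band matrices are the standard model of a thick wire. Numerical simulations \cite{CMI} and the supersymmetric method \cite{FM} indicated in the early 1990s that the localisation length is proportional to the square of the band width and to the square of the semicircle density. The theory of wires \cite{EL,Dor,MPK}, reviewed in \cite{Bee}, predicts more. The length should be proportional to the Dyson index $\beta$, so that it doubles when time-reversal symmetry is broken, and the smallest positive exponents should stand in the ratios $1:(1+\beta):(1+2\beta):\cdots$.

The order of magnitude is now understood. Upper bounds on the localisation length were improved in \cite{Sch,PSSS,CS,CPSS} until Drogin \cite{Dro} reached the square of the band width. Delocalisation up to this scale is due to Yau and Yin \cite{YY}, see also \cite{ER}, and the critical crossover is studied in \cite{GR}. Asymptotic formulas for the exponents themselves were obtained at fixed width and weak coupling \cite{SSB}, and at zero energy for a chiral model \cite{Sha}, where Newman's computation \cite{New} applies. We are not aware of a proof of the predicted constant, or of the predicted ratios, for a band matrix in one of the Wigner--Dyson classes.

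The closest exact results concern a different model, the continuous Schr\"odinger operator with a matrix white noise potential. Its density of states was recently computed in \cite{FLD,Fyo} and its Lyapunov spectrum by Grabsch \cite{Gra}. The latter result led us to look for a solvable lattice model. It turns out that the Gaussian block band matrix with flat variance profile, whose complex version is the model of \cite{YY}, is solvable.

Our strategy has a parallel in the work of Yahiaoui and Kieburg \cite{YK} on winding numbers. They replace a determinant built from two random matrices by a function of the ratio $K_1^{-1}K_2$. This ratio has an explicit law because P\'olya ensembles are closed under products and inverses, and the observable is then a derivative of a partition function expressed through Mellin transforms. Similar steps appear in our analysis of the growth of a determinant along the wire. P\'olya ensembles are not preserved by the addition of the on-site potential, so the main task is to find a law that is closed under all three operations.

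Section~\ref{sec:main} defines the model and the ratio, and states the results: Theorem~\ref{thm1} is the exact formula at finite $N$ and Theorem~\ref{thm2} gives the asymptotics of the smallest exponents. They are proved in Sections~\ref{sec:exact} and~\ref{sec:asymp}. Section~\ref{sec:concl} lists some remaining questions, and two appendices contain the integral identities we use.

\section{Preliminaries and main results}\label{sec:main}

\subsection{Lyapunov spectrum of a block band matrix}

Let $\F$ be $\R$, $\mathbb C$ or $\mathbb H$, and let $\beta=1,2,4$ be its real dimension. We write $\tr$ for the real part of the trace. The determinant of a Hermitian matrix is the product of its eigenvalues, and eigenvalues and singular values are counted over $\F$. We set $\vol\Psi=\det(\Psi^\dagger\Psi)^{1/2}$.

The block band matrix acts on sequences $\psi_n\in\F^N$, $n\in\mathbb Z$, by
\begin{equation}\label{model}
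(H\psi)_n=T_{n+1}\psi_{n+1}+V_n\psi_n+T_n^\dagger\psi_{n-1}.
\end{equation}
All blocks are independent. The $V_n$ are Hermitian with density proportional to $\exp(-\frac\beta4\tr V^2)$, and the $T_n$ are Ginibre matrices with density proportional to $\exp(-\frac\beta2\tr T^\dagger T)$. Thus every off-diagonal entry of $H$ inside the band has variance one. For large $N$, the density of states is the semicircle on $[-2\sqrt{3N},2\sqrt{3N}]$.

Fix $E\in\R$ and put $w_n=T_{n+1}\psi_{n+1}$. The equation $H\psi=E\psi$ reads
\begin{equation}\label{transfer}
\binom{\psi_n}{w_n}=\mathcal T_n\binom{\psi_{n-1}}{w_{n-1}},\qquad
\mathcal T_n=\begin{pmatrix}T_n&0\\V_n-E&1\end{pmatrix}^{-1}\begin{pmatrix}0&1\\-T_n^\dagger&0\end{pmatrix}.
\end{equation}
The $\mathcal T_n$ are independent and identically distributed, have finite logarithmic moments and preserve the form $\psi^\dagger w-w^\dagger\psi$. The singular values of $\mathcal S_n=\mathcal T_n\cdots\mathcal T_1$ therefore come in pairs $\sigma_i^{\pm1}$ with $\sigma_1\ge\dots\ge\sigma_N\ge1$. By the Furstenberg--Kesten theorem \cite{BL}, the limits
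\begin{equation}
\gamma_i(E)=\lim_{n\to\infty}\frac1n\log\sigma_i(\mathcal S_n),\qquad 1\le i\le N,
\end{equation}
exist almost surely and are deterministic. The localisation length, measured in matrix indices, is $\xi_N(E)=N/\gamma_N(E)$.

\subsection{Reduction to a ratio}

For $1\le k\le N$, let $\mathcal I_k$ be the set of \textit{isotropic frames}, that is, pairs $(u,w)$ of $N\times k$ matrices such that $u$ has rank $k$ and $u^\dagger w$ is Hermitian. Starting from $(u_0,w_0)\in\mathcal I_k$, define
\begin{gather}
Y_n=T_n^{-1}w_{n-1},\qquad \Phi_n=T_n^\dagger u_{n-1},\label{stepT}\\
(u_n,w_n)=\bigl(Y_n,\ (E-V_n)Y_n-\Phi_n\bigr)\,(1+Y_n^\dagger Y_n)^{-1/2}.\label{stepV}
\end{gather}
This is the recursion \eqref{transfer} with a normalisation at each step, so that
\begin{equation}\label{growth}
\log\vol\left[\mathcal S_n\binom{u_0}{w_0}\right]=\log\vol\binom{u_n}{w_n}+\frac12\sum_{m=1}^n\log\det(1+Y_m^\dagger Y_m).
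\end{equation}
The growth of volumes is thus governed by the ratio $Y=T^{-1}w$ alone. The normalisation divides the solution by the square root of its accumulated mass $1+\sum_{m=1}^n\psi_m^\dagger\psi_m$, as in the double commutation method for Jacobi operators \cite{GT}.

\subsection{A log-gas of Bures type}

Throughout, we set
\begin{equation}
c=\frac\beta2-1,\qquad b_k=\frac{\beta(N-k)-1}{2}.
\end{equation}
On the set $1>s_1>\dots>s_k>0$ we consider the function
\begin{equation}\label{gas}
p_k(\mathbf s)=\prod_{i<l}\frac{(s_i-s_l)^\beta}{(s_i+s_l)^{\beta/2}}\ \prod_{i=1}^k\frac{s_i^{b_k}(1-s_i)^{c}}{(1+s_i)^{\beta N/2}}\,e^{\beta E^2s_i/4}.
\end{equation}
It is integrable, because the first product is at most one and $b_k,c>-1$. We write $\PP_k$ for the corresponding probability measure and $\E_k$ for its expectation. For $\beta=2$, the pair interaction is that of the Bures ensemble. The partition function is the Mellin transform
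\begin{equation}
\mathscr Z_k(z)=\int p_k(\mathbf s)\prod_{i=1}^k\Bigl(\frac{1-s_i}{1+s_i}\Bigr)^{z}\dd\mathbf s,\qquad \operatorname{Re}z>-\frac\beta2 .
\end{equation}

\subsection{Main results}

The first result determines the whole Lyapunov spectrum.

\begin{theorem}\label{thm1}
For $\beta\in\{1,2,4\}$, $1\le k\le N$ and $E\in\R$,
\begin{equation}\label{exact}
\gamma_1(E)+\dots+\gamma_k(E)=-\frac12\frac{\mathscr Z_k'(0)}{\mathscr Z_k(0)}=\E_k\Bigl(\sum_{i=1}^k\artanh s_i\Bigr).
\end{equation}
\end{theorem}

\begin{example}
Take $N=1$, $\beta=2$ and $E=0$. Then $s_1=\tan^2\theta$ with $\theta$ uniform on $(0,\pi/4)$, and $\artanh s_1=-\frac12\log\cos2\theta$. Hence $\gamma_1(0)=\frac12\log2$. For $N=1$, the operator is the Lax matrix of the Toda chain in thermal equilibrium. Its density of states, which determines $\gamma_1$ by the Thouless formula, is known \cite{ABG,DS,Spo}.
\end{example}

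For large $N$, the exponent $\gamma_N$ is of order $1/N$ and is the difference of two expectations of order $N$. The second result evaluates this difference.

\begin{theorem}\label{thm2}
Let $\beta\in\{1,2,4\}$, and fix $\tau\in(-2,2)$ and an integer $j\ge1$. Then
\begin{equation}\label{limit}
\lim_{N\to\infty}N\,\gamma_{N+1-j}\bigl(\tau\sqrt{3N}\bigr)=\frac{3\,\bigl(1+\beta(j-1)\bigr)}{\beta\,(4-\tau^2)}.
\end{equation}
In particular, $\xi_N(\tau\sqrt{3N})\sim\beta(4-\tau^2)N^2/3$.
\end{theorem}

\begin{remark}
The physical prediction \cite{Bee} for these exponents is $(1+\beta(j-1))/(\beta\mathsf g)$, where $\mathsf g$ is the classical dimensionless conductance of one link. With the semicircle density $\rho=\sqrt{4-\tau^2}/(2\pi)$, the golden rule gives $\mathsf g=4\pi^2(N\rho)^2/(3N)=N(4-\tau^2)/3$. This agrees with \eqref{limit}.
\end{remark}

\section{Partition function and proof of Theorem \ref{thm1}}\label{sec:exact}

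We equip $\mathcal I_k$ with the measure $\dd\lambda=\delta(u^\dagger w-w^\dagger u)\,\dd u\,\dd w$, whose properties are collected in Appendix~\ref{appA}. Define two functions on $\mathcal I_k$ by
\begin{align}
f(u,w)&=\mathbf 1_{u^\dagger u<1}\det(1-u^\dagger u)^{c}\exp\Bigl(-\frac\beta2\tr w^\dagger w+\frac\beta4\tr(u^\dagger w)^2+\frac{\beta E}2\tr u^\dagger w\Bigr),\\
g(Y,\Phi)&=\det(1+Y^\dagger Y)^{-\beta N/2}\exp\Bigl(-\frac\beta2\tr\Phi^\dagger\Phi-\frac\beta4\tr(Y^\dagger\Phi)^2+\frac{\beta E}2\tr Y^\dagger\Phi\Bigr).
\end{align}
We will show that \eqref{stepT} sends the law $f\dd\lambda$ to $g\,\dd\lambda$ and that \eqref{stepV} sends it back. All laws are understood to be normalised.

We use the polar coordinates
\begin{equation}\label{polar}
u=Q\binom{\sqrt a}{0}O^\dagger,\qquad w=Q\binom{a^{-1/2}h}{v}O^\dagger .
\end{equation}
Here $Q$ and $O$ are unitary over $\F$, $a=\diag(a_1,\dots,a_k)$ is positive, $h$ is Hermitian and $v$ has size $(N-k)\times k$. For $(Y,\Phi)$ we use the same coordinates with $r=\diag(r_1,\dots,r_k)$ in place of $a$, and we then set $a=r/(1+r)$. In both cases we put
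\begin{equation}
\omega_{il}=\frac1{a_i}+\frac1{a_l}-1,\qquad s_i=\frac1{\omega_{ii}}=\frac{a_i}{2-a_i}.
\end{equation}

\begin{lemma}\label{lem:polar}
The measures $f\dd\lambda$ and $g\,\dd\lambda$ are finite, and both are described as follows. The matrices $Q$ and $O$ are Haar distributed and independent of each other and of $(a,h,v)$. The ordered $s_i$ have law $\PP_k$. Given $a$, the matrix $v$ is a Ginibre matrix independent of $h$, and
\begin{equation}\label{hlaw}
h_{il}=\frac{E}{\omega_{ii}}\delta_{il}+\omega_{il}^{-1/2}\,\Gamma_{il},
\end{equation}
where $\Gamma$ is a $k\times k$ Gaussian Hermitian matrix normalised like $V_n$.
\end{lemma}

\begin{proof}
We have $\tr w^\dagger w=\tr v^\dagger v+\frac12\sum_{i,l}(a_i^{-1}+a_l^{-1})|h_{il}|^2$, and similarly for $\Phi$. Since $r_i^{-1}+r_l^{-1}+1=\omega_{il}$, the exponentials in $f$ and $g$ both equal
\[
\exp\Bigl(-\frac\beta2\tr v^\dagger v-\frac\beta4\sum_{i,l}\omega_{il}|h_{il}|^2+\frac{\beta E}2\tr h\Bigr).
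\]
This gives the conditional law of $(h,v)$. The integral over $(h,v)$ is proportional to
\[
\mathcal G(a)=\prod_i\omega_{ii}^{-1/2}e^{\beta E^2/(4\omega_{ii})}\prod_{i<l}\omega_{il}^{-\beta/2}.
\]
Put $q=\beta(N-2k+1)/2-1$. By \eqref{lambdapolar}, the law of $a$ under $f\dd\lambda$ is proportional to
\begin{equation}\label{alaw}
|\Delta(a)|^\beta\prod_ia_i^q(1-a_i)^c\ \mathcal G(a)\,\dd a,
\end{equation}
where $\Delta$ is the Vandermonde determinant. Under $g\,\dd\lambda$ we find $|\Delta(r)|^\beta\prod_ir_i^q(1+r_i)^{-\beta N/2}\,\mathcal G(a)\,\dd r$. Substituting $r_i=a_i/(1-a_i)$ produces the factor $1-a_i$ with exponent $-\beta(k-1)-q+\beta N/2-2=c$. So we obtain \eqref{alaw} again.

Finally, we substitute
\[
a_i=\frac{2s_i}{1+s_i},\qquad 1-a_i=\frac{1-s_i}{1+s_i},\qquad \omega_{il}=\frac{s_i+s_l}{2s_is_l}.
\]
The exponent of $s_i$ becomes $q+\frac12+\frac\beta2(k-1)=b_k$, and that of $1+s_i$ becomes $-\beta(k-1)-q-c-2=-\beta N/2$. The result is \eqref{gas}.
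\end{proof}

The next statement is the closure under multiplication and inversion.

\begin{proposition}\label{prop:T}
If $(u,w)$ has law $f\dd\lambda$ and $T$ is an independent Ginibre matrix, then $(Y,\Phi)=(T^{-1}w,T^\dagger u)$ has law $g\,\dd\lambda$.
\end{proposition}

\begin{proof}
For fixed $T$, the map preserves $\lambda$ by Lemma~\ref{lem:lambda}. So the conditional density of $(Y,\Phi)$ is proportional to $f((T^\dagger)^{-1}\Phi,TY)$, with a constant independent of $T$. Put $W=T^\dagger T$. Then
\[
u^\dagger w=Y^\dagger\Phi,\qquad \tr w^\dagger w=\tr WYY^\dagger,\qquad \det(1-u^\dagger u)=\frac{\det(W-\Phi\Phi^\dagger)}{\det W},
\]
and the condition $u^\dagger u<1$ is equivalent to $W>\Phi\Phi^\dagger$. The density of $W$ is proportional to $\det(W)^c\exp(-\frac\beta2\tr W)$, so the powers of $\det W$ cancel. After the shift $W\to W+\Phi\Phi^\dagger$, identity \eqref{wishart} gives
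\[
\int_{W>\Phi\Phi^\dagger}\det(W-\Phi\Phi^\dagger)^c\,e^{-\frac\beta2\tr W(1+YY^\dagger)}\dd W
\ \propto\ \frac{e^{-\frac\beta2\tr\Phi^\dagger\Phi-\frac\beta2\tr(Y^\dagger\Phi)^2}}{\det(1+Y^\dagger Y)^{\beta N/2}}.
\]
Multiplying by the remaining factor $\exp(\frac\beta4\tr(Y^\dagger\Phi)^2+\frac{\beta E}2\tr Y^\dagger\Phi)$ yields $g$.
\end{proof}

The closure under addition is where the equality of the variances of $V_n$ and $T_n$ is used.

\begin{proposition}\label{prop:V}
If $(Y,\Phi)$ has law $g\,\dd\lambda$ and $V$ is independent of it and distributed like $V_n$, then the frame defined by \eqref{stepV} has law $f\dd\lambda$.
\end{proposition}

\begin{proof}
Represent $(Y,\Phi)$ as in Lemma~\ref{lem:polar}. The matrix $Q^\dagger VQ$ has the law of $V$ and is independent of $(Q,O,a,h,v)$. Let $V_{11}$ be its upper left $k\times k$ block and $V_{21}$ the block below it. Since $(1+Y^\dagger Y)^{-1/2}=O\sqrt{1-a}\,O^\dagger$, the new frame has the form \eqref{polar} with the same $Q$, $O$ and $a$, and with
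\[
h'=Ea-\sqrt a\,V_{11}\sqrt a-\sqrt{1-a}\,h\sqrt{1-a},\qquad v'=-V_{21}\sqrt a-v\sqrt{1-a}.
\]
Given $a$, these matrices are independent and Gaussian, and $v'$ is a Ginibre matrix. The identities
\[
a_i-\frac{1-a_i}{\omega_{ii}}=\frac1{\omega_{ii}},\qquad a_ia_l+\frac{(1-a_i)(1-a_l)}{\omega_{il}}=\frac1{\omega_{il}}
\]
show that $h'$ has the means and variances of \eqref{hlaw}. Lemma~\ref{lem:polar} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Draw $\Psi=\binom{u_0}{w_0}$ from $f\dd\lambda$, independently of $H$. By Propositions~\ref{prop:T} and~\ref{prop:V}, the sequence $(Y_n,u_n,w_n)_{n\ge1}$ is stationary. By Lemma~\ref{lem:polar},
\[
\tfrac12\log\det(1+Y_n^\dagger Y_n)=-\tfrac12\sum_i\log(1-a_i)=\sum_i\artanh s_i,
\]
and this variable is integrable. Divide \eqref{growth} by $n$. The first term on the right tends to zero in probability. By Birkhoff's theorem, the second converges almost surely to a random variable whose mean is the right-hand side of \eqref{exact}. It remains to show that the left-hand side tends to $\gamma_1+\dots+\gamma_k$ in probability.

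The group preserving the form is $\mathrm{Sp}(2N,\R)$, $\mathrm U(N,N)$ or $\mathrm{SO}^*(4N)$. By its Cartan decomposition, the first $k$ right singular vectors of $\mathcal S_n$ can be chosen to form an orthonormal frame $P_n$ that spans an isotropic plane and is independent of $\Psi$. We have
\begin{equation}\label{sandwich}
\vol(P_n^\dagger\Psi)\le\frac{\vol(\mathcal S_n\Psi)}{\sigma_1\cdots\sigma_k}\le\vol\Psi .
\end{equation}
The group is connected and acts transitively on the isotropic $k$-planes. These therefore form a connected real-analytic manifold, on which the plane spanned by $\Psi$ has an absolutely continuous law. For a fixed orthonormal isotropic frame $P$, the ratio $\vol(P^\dagger\Psi)^2/\vol(\Psi)^2$ is an analytic function of this plane and equals one at $P$. Hence it is almost surely positive.

The functions $P\mapsto\PP(\vol(P^\dagger\Psi)\le t)$ are thus upper semicontinuous on a compact set and decrease to zero as $t\downarrow0$. By Dini's theorem they do so uniformly. The logarithms of both bounds in \eqref{sandwich} are therefore tight, which proves the claim.
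\end{proof}

\section{Asymptotics of the smallest exponents and proof of Theorem \ref{thm2}}\label{sec:asymp}

From now on $E=\tau\sqrt{3N}$, $k=N+1-j$ and $N$ is large. The numbers $b=b_k$ and
\[
\kappa=2(1+b)=1+\beta(j-1)
\]
do not depend on $N$. Constants $C,c_1,c_2>0$ may depend on $\beta$, $\tau$ and $j$. With
\begin{equation}
\ell(s,t)=\log|s-t|-\tfrac12\log(s+t),\qquad U(s)=\tfrac12\log(1+s)-\tfrac34\tau^2s,
\end{equation}
the density \eqref{gas} becomes
\begin{equation}\label{gas2}
p_k(\mathbf s)=e^{\beta\mathcal H(\mathbf s)}\prod_is_i^b(1-s_i)^c,\qquad \mathcal H(\mathbf s)=\sum_{i<l}\ell(s_i,s_l)-N\sum_iU(s_i).
\end{equation}

We do not expand the two expectations whose difference is $\gamma_k$. Instead we couple the two gases monotonically, which writes $\gamma_k$ as an integral against a positive measure $\Pi$. A loop equation then determines $\Pi$ from the law of large numbers alone. The proof has four steps.
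\begin{itemize}
\item Section~\ref{sec:eq} finds the equilibrium measure and proves concentration around it.
\item Section~\ref{sec:coup} constructs $\Pi$ and derives an exact identity for it.
\item Section~\ref{sec:weak} computes the weak limit of $N\Pi$.
\item Section~\ref{sec:edge} controls the singularity of $\artanh$ at $s=1$.
\end{itemize}

\subsection{The equilibrium measure}\label{sec:eq}

Put $s=\sech x$ and $t=\sech x'$ with $x,x'>0$. Then
\begin{equation}\label{conv}
\ell(s,t)=\tfrac12\log\tfrac{st}2+\mathcal K(x-x')+\mathcal K(x+x'),\qquad
\mathcal K(x)=\log\bigl|2\sinh\tfrac x2\bigr|-\tfrac12\log\bigl(2\cosh\tfrac x2\bigr).
\end{equation}
Write $\widehat\phi(\xi)=\int_\R\phi(x)e^{-\ii\xi x}\dd x$. By \eqref{F1},
\begin{equation}\label{symbol}
\widehat{\mathcal K''}(\xi)=\frac{\pi\xi\,(2\cosh\pi\xi-1)}{2\sinh\pi\xi}.
\end{equation}
With $\zeta=\cosh(x/3)$, define the even function
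\begin{equation}\label{rho}
\varrho(x)=\frac{\zeta}{\sqrt3\,\pi\,(\zeta^2-\frac14)}\left[1-\frac{\tau^2}4+\frac{\tau^2}{16(\zeta^2-\frac34)^2}\right].
\end{equation}
It is positive because $|\tau|<2$. In Appendix~\ref{appB} we check that
\begin{equation}\label{rhohat}
\widehat\varrho(\xi)=\frac{2+3\tau^2\,\xi\sinh(\pi\xi/2)}{2\cosh\pi\xi-1}.
\end{equation}
In particular $\int_0^\infty\varrho\,\dd x=1$. Let $\mu$ be the image of $\varrho(x)\dd x$ on $(0,\infty)$ under $x\mapsto\sech x$. Its density is smooth on $(0,1)$ and lies between two constant multiples of $s^{-2/3}(1-s)^{-1/2}$.

\begin{lemma}\label{lem:EL}
The function $\int\ell(s,t)\,\dd\mu(t)-U(s)$ is constant on $(0,1)$.
\end{lemma}

\begin{proof}
By \eqref{conv}, it equals $\mathcal K*\varrho-\log\cosh(x/2)+\frac34\tau^2\sech x$ up to a constant. This function of $x$ is even. By \eqref{symbol}, \eqref{rhohat}, \eqref{F1} and \eqref{F2}, the Fourier transform of its second derivative is
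\[
\frac{\pi\xi}{\sinh\pi\xi}\Bigl(1+\frac32\tau^2\xi\sinh\frac{\pi\xi}2\Bigr)-\frac{\pi\xi}{\sinh\pi\xi}-\frac34\tau^2\frac{\pi\xi^2}{\cosh(\pi\xi/2)}=0.\qedhere
\]
\end{proof}

The following estimate adapts a standard argument for log-gases, see \cite{MMS}. We set $\eta_0=N^{-4/5}$.

\begin{lemma}\label{lem:conc}
Under $\PP_k$ there is an event of probability at least $1-e^{-N}$ on which the following statements hold.
\begin{itemize}
\item[(i)] The empirical measure $\mu_k$ of the $s_i$ converges weakly to $\mu$ as $N\to\infty$, uniformly over the event.
\item[(ii)] For $\eta\in[\eta_0,1]$, we have $\sum_i(1+\eta-s_i)^{-1}\ge c_1N\eta^{-1/2}$.
\end{itemize}
The same is true under $\PP_{k-1}$.
\end{lemma}

\begin{proof}
Let $\varepsilon=N^{-3}$ and $\ell_\varepsilon(s,t)=\log|s-t+\ii\varepsilon|-\frac12\log|s+t+\ii\varepsilon|$. Then
\[
0\le\ell_\varepsilon-\ell\le\tfrac12\log\bigl(1+\varepsilon^2/(s-t)^2\bigr),\qquad|\ell_\varepsilon(s,s)|\le C\log N.
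\]
An interval of length $r$ has $\mu$-measure at most $Cr^{1/3}$, so $\int(\ell_\varepsilon-\ell)(s,t)\,\dd\mu(t)\le C/N$ for all $s$. Put $\nu=\mu_k-\mu$ and
\[
\mathcal D^2=\int_0^\infty e^{-\varepsilon\xi}\,|\widehat\nu(\xi)|^2\,\frac{\dd\xi}\xi .
\]
Since $\nu$ has total mass zero, \eqref{F4} gives
\[
\iint\ell_\varepsilon\,\dd\nu\,\dd\nu=-\int_0^\infty e^{-\varepsilon\xi}\Bigl(|\widehat\nu|^2-\frac12\operatorname{Re}\widehat\nu^{\,2}\Bigr)\frac{\dd\xi}\xi\le-\frac12\mathcal D^2.
\]
Let $I=\frac12\iint\ell\,\dd\mu\,\dd\mu-\int U\dd\mu$. We replace $\ell$ by $\ell_\varepsilon$ in $\mathcal H$, add the diagonal terms and expand around $\mu$. By Lemma~\ref{lem:EL} the linear term is $O(N)$, so
\[
\mathcal H\le k^2I-\tfrac14k^2\mathcal D^2+CN\log N .
\]
The measure $\mu$ has finite entropy relative to $s^b(1-s)^c\dd s$. Jensen's inequality with respect to $\mu^{\otimes k}$ therefore gives $\log\int_{(0,1)^k}p_k\ge\beta k^2I-CN$, where $p_k$ is extended symmetrically. Hence $\PP_k(\mathcal D>N^{-9/20})\le e^{-N}$.

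For real $s_0$ and $\eta\ge\varepsilon$, the Cauchy--Schwarz inequality gives
\[
\left|\int\frac{\eta\,\dd\nu(s)}{(s-s_0)^2+\eta^2}\right|\le\int_0^\infty e^{-\eta\xi}|\widehat\nu(\xi)|\,\dd\xi\le\frac{\mathcal D}\eta .
\]
On the event $\mathcal D\le N^{-9/20}$ this proves (i). For (ii), take $s_0=1$ and note that $(1+\eta-s)^{-1}\ge\frac12\eta/((1-s)^2+\eta^2)$. The $\mu$-integral of the right-hand side is at least a constant times $\eta^{-1/2}$, whereas $\mathcal D/\eta\le N^{-1/20}\eta^{-1/2}$. The statement for $\PP_{k-1}$ is the case $j+1$.
\end{proof}

\subsection{Monotone coupling and the loop equation}\label{sec:coup}

\begin{lemma}\label{lem:coup}
There is a coupling of $\mathbf s\sim\PP_k$ and $(\tilde s_1,\dots,\tilde s_{k-1})\sim\PP_{k-1}$ such that $\tilde s_i\le s_i$ for all $i$, where we set $\tilde s_k=0$.
\end{lemma}

\begin{proof}
The ordered configurations form a sublattice of $\R^{k-1}$, and
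\[
\partial_s\partial_t\ell=(s-t)^{-2}+\tfrac12(s+t)^{-2}>0.
\]
So $p_{k-1}$ is log-supermodular, and the FKG inequality \cite{KR} states that increasing functions are positively correlated under $\PP_{k-1}$. Since $b_{k-1}=b_k+\beta/2$, the conditional law of $(s_1,\dots,s_{k-1})$ under $\PP_k$ given $s_k=t$ has a density with respect to $\PP_{k-1}$ proportional to
\[
\prod_{i<k}\mathbf 1_{s_i>t}\left(\frac{(s_i-t)^2}{s_i(s_i+t)}\right)^{\beta/2}.
\]
This function is increasing. Hence the conditional law stochastically dominates $\PP_{k-1}$ for every $t$, and Strassen's theorem \cite{Str} provides the coupling.
\end{proof}

Define the positive measure $\Pi$ on $[0,1]$, with total mass $\|\Pi\|$, by
\begin{equation}
\int\phi\,\dd\Pi=\E\sum_{i=1}^k\int_{\tilde s_i}^{s_i}\phi(s)\,\dd s .
\end{equation}
Theorem~\ref{thm1} gives
\begin{equation}\label{gammaPi}
\gamma_k=\int\frac{\dd\Pi(s)}{1-s^2}.
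\end{equation}

We next use loop equations in the manner of \cite{Joh}. Call $F\in C^2[0,1]$ \textit{admissible} if $F(0)=F(1)=0$, and set
\begin{align}
D_F(s,t)&=\frac{F(s)-F(t)}{s-t}-\frac{F(s)+F(t)}{2(s+t)},\\
\mathcal L_F(\mathbf s)&=\sum_{i=1}^k\Bigl[F'(s_i)+b\frac{F(s_i)}{s_i}-c\frac{F(s_i)}{1-s_i}-\beta NU'(s_i)F(s_i)\Bigr]+\beta\sum_{i<l}D_F(s_i,s_l).
\end{align}
Writing $F(s)=s\,\chi(s)$ with $\chi\in C^1[0,1]$, we have
\begin{equation}\label{plus}
\partial_s\frac{F(s)+F(t)}{s+t}=\frac{s\chi'(s)}{s+t}+\frac{t\,(\chi(s)-\chi(t))}{(s+t)^2}.
\end{equation}
Thus $\partial_sD_F$ is bounded, and it is continuous on $[0,1]^2$ except at $(0,0)$.

\begin{lemma}\label{lem:loop}
Let $\mathbf s^\theta=(1-\theta)\tilde{\mathbf s}+\theta\mathbf s$. For every admissible $F$,
\begin{equation}\label{loop}
\E\sum_{i=1}^k(s_i-\tilde s_i)\int_0^1\partial_i\mathcal L_F(\mathbf s^\theta)\,\dd\theta=-\frac\kappa2F'(0).
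\end{equation}
\end{lemma}

\begin{proof}
The left-hand side equals $\E\mathcal L_F(\mathbf s)-\E\mathcal L_F(\tilde{\mathbf s})$. Apply the change of variables $s_i\to s_i+\epsilon F(s_i)$ in $\int p_k$ and differentiate at $\epsilon=0$. All logarithmic derivatives are bounded, and we obtain $\E\mathcal L_F(\mathbf s)=0$.

In $\mathcal L_F(\tilde{\mathbf s})$, the particle at zero contributes $(1+b)F'(0)$ to the first sum. Its interaction with particle $i$ is $\beta D_F(\tilde s_i,0)=\frac\beta2F(\tilde s_i)/\tilde s_i$, which raises $b_k$ to $b_{k-1}$. So $\mathcal L_F(\tilde{\mathbf s})-(1+b)F'(0)$ is the corresponding observable for $\PP_{k-1}$, and its mean is zero.
\end{proof}

Let $\Omega$ be the event on which the conclusions of Lemma~\ref{lem:conc} hold for both gases. Its complement has probability at most $2e^{-N}$. The distribution function of $\mathbf s^\theta$ lies between those of $\tilde{\mathbf s}$ and $\mathbf s$. So on $\Omega$, statements (i) and (ii) hold for $\mathbf s^\theta$, uniformly in $\theta\in[0,1]$.

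\subsection{The weak limit of the displacement}\label{sec:weak}

For admissible $F$, put
\[
\Xi F(s)=\int D_F(s,t)\,\dd\mu(t)-U'(s)F(s).
\]
The functions $\partial_sD_F(s,\cdot)$ are uniformly bounded and equicontinuous away from $t=0$, and $\mu$ has no atom. Therefore, uniformly on $\Omega$,
\[
\partial_i\mathcal L_F(\mathbf s^\theta)=\beta N\bigl[(\Xi F)'(s_i^\theta)+o(1)\bigr].
\]
Outside $\Omega$ this derivative is $O(N)$. Hence \eqref{loop} gives
\begin{equation}\label{linear}
\beta N\int(\Xi F)'\,\dd\Pi=-\frac\kappa2F'(0)+o(N)\|\Pi\|+o(1).
\end{equation}

\begin{lemma}\label{lem:F}
For each integer $m\ge1$ there is an admissible $F$ such that $\Xi F+s^m$ is constant and
\begin{equation}
F'(0)=\frac{12\sqrt3}{\pi(4-\tau^2)}\int_0^1ms^{m-1}\sinh\frac{x(s)}3\,\dd s,
\end{equation}
where $x(s)>0$ is defined by $s=\sech x(s)$.
\end{lemma}

\begin{proof}
Let $\phi(x)=\sech^mx$ and define the real odd function $J$ by
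\[
\widehat J(\xi)=\frac{-2\ii\sinh(\pi\xi)\,\widehat\phi(\xi)}{\pi(2\cosh\pi\xi-1)}.
\]
By \eqref{F2}, the poles of $\widehat\phi$ are simple and lie in $\ii\mathbb Z$, so they are cancelled by $\sinh\pi\xi$. Both $\widehat J$ and $\widehat\varrho$ decay exponentially in horizontal strips, and their only possible pole in $0\le\operatorname{Im}\xi\le3/2$ is $\ii/3$. Shifting the contour of the inverse transform gives, as $x\to+\infty$,
\[
J(x)=\frac{\widehat\phi(\ii/3)}{\pi^2}e^{-x/3}+O(e^{-3x/2}),\qquad
\varrho(x)=\frac{4-\tau^2}{2\sqrt3\,\pi}e^{-x/3}+O(e^{-3x/2}).
\]
The same error bound holds for all derivatives. Define
\[
F(s)=s\tanh(x)\,\frac{J(x)}{\varrho(x)},\qquad s=\sech x .
\]
As a function of $x$ this is smooth, even and zero at $x=0$. So $F$ is smooth on $(0,1]$ and $F(1)=0$. Near $s=0$ we get $F(s)=As+O(s^{13/6})$, and this expansion may be differentiated twice, where
\[
A=\frac{2\sqrt3\,\widehat\phi(\ii/3)}{\pi(4-\tau^2)},\qquad
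\widehat\phi(\ii/3)=2\int_0^\infty\phi(x)\cosh\frac x3\,\dd x=6\int_0^1ms^{m-1}\sinh\frac{x(s)}3\,\dd s .
\]
Thus $F$ is admissible and $F'(0)$ has the stated value.

We have $D_F=F(s)\partial_s\ell+F(t)\partial_t\ell$. By Lemma~\ref{lem:EL}, the principal value integral of the first term against $\mu$ cancels $U'(s)F(s)$. Moreover $F(t)\partial_t=-(J/\varrho)(x')\,\partial_{x'}$. Using \eqref{conv} and integrating by parts, we find
\[
\Xi F(s)=\mathrm{p.v.}\!\int F(t)\,\partial_t\ell(s,t)\,\dd\mu(t)=(\mathcal K*J')(x)+\mathrm{const}.
\]
By \eqref{symbol}, the second derivative of $\mathcal K*J'$ has Fourier transform $\xi^2\widehat\phi(\xi)$. So the even function $\mathcal K*J'+\phi$ is constant.
\end{proof}

Taking $m=1$ in Lemma~\ref{lem:F} and inserting $F$ in \eqref{linear}, we obtain
\begin{equation}\label{mass}
\|\Pi\|\le C/N.
\end{equation}
The error terms in \eqref{linear} are therefore $o(1)$ for every $m$, and all moments of $N\Pi$ converge. Consequently,
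\begin{equation}\label{weak}
N\,\dd\Pi(s)\ \longrightarrow\ \frac{6\sqrt3\,\kappa}{\pi\beta(4-\tau^2)}\,\sinh\frac{x(s)}3\,\dd s\qquad\text{weakly on }[0,1].
\end{equation}

\subsection{Uniform integrability at the hard edge}\label{sec:edge}

Write $y=1-s$ and $G(\eta)=\int(y+\eta)^{-2}\,\dd\Pi$.

\begin{lemma}\label{lem:UI}
For all sufficiently small $\delta>0$, we have $\limsup_{N\to\infty}N\int_0^\delta G(\eta)\,\dd\eta\le C\sqrt\delta$.
\end{lemma}

\begin{proof}
For $\eta\in(0,1]$ we use the admissible function
\[
F(s)=\frac{s(1-s)}{1+\eta-s}=s+\eta-\frac{\eta(1+\eta)}{y+\eta},\qquad F'(0)=\frac1{1+\eta}.
\]
Here $\chi=y/(y+\eta)$ takes values in $[0,1]$ and $|\chi'|=\eta/(y+\eta)^2$. The last term of \eqref{plus} is at most $2$ in absolute value. For $s\ge\frac12$ this follows from $|\chi(s)-\chi(t)|\le1$, and for $s\le\frac12$ from $|\chi(s)-\chi(t)|\le2|s-t|$. Direct differentiation now gives, uniformly in $\eta$ and in the configuration,
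\begin{equation}\label{deriv}
-\frac{\partial_i\mathcal L_F}{1+\eta}=\frac{2\eta}{(y_i+\eta)^3}+\frac c{(y_i+\eta)^2}+\frac{\beta\eta}{(y_i+\eta)^2}\sum_{l\ne i}\frac1{y_l+\eta}+O(N)\Bigl(1+\frac\eta{(y_i+\eta)^2}\Bigr).
\end{equation}

Put $\eta_*=\max(\eta,\eta_0)$. On $\Omega$, the sum over $l$ is at least $c_1N\eta_*^{-1/2}-\eta_*^{-1}\ge\frac12c_1N\eta_*^{-1/2}$. Outside $\Omega$ it is nonnegative, and the contribution of this event to $\eta G(\eta)$ is at most $2Ne^{-N}$. Define
\[
B(\eta)=\int\Bigl[\frac{2\eta}{(y+\eta)^3}+\frac c{(y+\eta)^2}\Bigr]\dd\Pi .
\]
Inserting \eqref{deriv} in \eqref{loop} and using \eqref{mass}, we obtain
\[
B(\eta)+\tfrac12c_1N\eta\,\eta_*^{-1/2}G(\eta)\le C+CN\eta\,G(\eta).
\]
There is a fixed $\delta_0>0$ such that the last term can be absorbed when $\eta\le\delta_0$. Thus
\begin{equation}\label{key}
B(\eta)+c_2N\eta\,\eta_*^{-1/2}G(\eta)\le C,\qquad 0<\eta\le\delta_0 .
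\end{equation}

Suppose first that $\eta_0\le\eta\le\delta_0$. Since $c\ge-\frac12$, we have $B\ge-G/2$. As $N\sqrt\eta\ge N^{3/5}$, inequality \eqref{key} gives
\begin{equation}\label{meso}
G(\eta)\le\frac C{N\sqrt\eta}.
\end{equation}
This bounds the integral over $[\eta_0,\delta]$ by $C\sqrt\delta/N$.

For $\eta<\eta_0$, we integrate \eqref{key} against $\eta^{\alpha-1}\dd\eta$ with $\alpha=3/5$. Note that $\alpha+c>0$. This implies that $\E\sum_iy_i^{\alpha-1}$ is finite, and hence so is $\int y^{\alpha-2}\dd\Pi$. Fubini's theorem and Euler's beta integral give
\[
\int_0^\infty\eta^{\alpha-1}B(\eta)\,\dd\eta=(\alpha+c)\,\Gamma(\alpha)\Gamma(2-\alpha)\int y^{\alpha-2}\,\dd\Pi .
\]
The part of this integral over $\eta\ge\eta_0$ is $O(1/N)$. Indeed $|B|\le3G$, and we may use \eqref{meso} for $\eta\le\delta_0$ and $G\le\|\Pi\|/\eta^2$ for $\eta\ge\delta_0$. Since $\eta_0^\alpha\ge1/N$, we conclude that
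\[
\int y^{\alpha-2}\,\dd\Pi+N\eta_0^{-1/2}\int_0^{\eta_0}\eta^\alpha G(\eta)\,\dd\eta\le C\eta_0^\alpha .
\]
With $\eta_1=N^{-7/5}$, this yields
\begin{align*}
\int_0^{\eta_1}G\,\dd\eta&=\int\frac{\eta_1\,\dd\Pi}{y(y+\eta_1)}\le\eta_1^{1-\alpha}\int y^{\alpha-2}\,\dd\Pi\le C\eta_1^{1-\alpha}\eta_0^\alpha=CN^{-26/25},\\
\int_{\eta_1}^{\eta_0}G\,\dd\eta&\le C\eta_1^{-\alpha}\eta_0^{\alpha+1/2}N^{-1}=CN^{-26/25}.
\end{align*}
Both contributions are $o(1/N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
For $y\le\delta$ we have
\[
\frac1{1-s^2}\le\frac1y\le2\int_0^\delta\frac{\dd\eta}{(y+\eta)^2}.
\]
By Lemma~\ref{lem:UI}, the contribution of $s\ge1-\delta$ to $N\gamma_k$ in \eqref{gammaPi} is asymptotically at most $C\sqrt\delta$. We apply \eqref{weak} on $[0,1-\delta]$ and let $\delta\to0$. Since $|\dd s|/(1-s^2)=\dd x/\sinh x$, identity \eqref{F5} gives
\[
\lim_{N\to\infty}N\gamma_k=\frac{6\sqrt3\,\kappa}{\pi\beta(4-\tau^2)}\int_0^\infty\frac{\sinh(x/3)}{\sinh x}\,\dd x=\frac{3\kappa}{\beta(4-\tau^2)}.\qedhere
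\]
\end{proof}

\section{Conclusion}\label{sec:concl}

The Gaussian block band matrix with flat variance profile is exactly solvable in the three Wigner--Dyson classes. Once a solution is normalised by its accumulated mass, its growth depends on a single ratio of matrices whose law reproduces itself along the wire. The sum of the $k$ largest Lyapunov exponents is then a linear statistic of a gas of $k$ particles. For large $N$ this gives
\[
\gamma_{N+1-j}\sim\frac{3\,(1+\beta(j-1))}{\beta\,(4-\tau^2)\,N}.
\]
The factor $1+\beta(j-1)$ is exact at finite $N$ in the identity \eqref{loop}, where it comes from the particle placed at the origin. The factor $4-\tau^2$ is the amplitude of the singularity of the equilibrium measure at the same point.

Our results concern the Lyapunov exponents of this particular Gaussian model. Their universality with respect to the distribution of the entries and the variance profile remains open, since Proposition~\ref{prop:V} relies on both. At the band edges $\tau=\pm2$ the leading singularity of \eqref{rho} disappears, and Theorem~\ref{thm1} offers a starting point for the corresponding scaling limit. It would also be interesting to find a similar closed family for the chiral chain with $V_n=0$ at nonzero energy, which belongs to the symmetry class studied in \cite{YK}.

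\appendix

\section{Matrix integral identities}\label{appA}

We use two standard facts, see \cite{For,FK}. First, Lebesgue measure on $N\times k$ matrices over $\F$ induces the density $|\Delta(a)|^\beta\prod_ia_i^{\beta(N-k+1)/2-1}$ on the squared singular values, with Haar distributed singular vectors. Second, for an $N\times N$ Ginibre matrix $T$, the matrix $W=T^\dagger T$ has density proportional to $\det(W)^c\exp(-\frac\beta2\tr W)$, and for $M>0$
\begin{equation}\label{wishart}
\int_{W>0}\det(W)^c\,e^{-\frac\beta2\tr WM}\,\dd W\ \propto\ \det(M)^{-\beta N/2}.
\end{equation}

The map $(u,w)\mapsto u^\dagger w-w^\dagger u$ takes values in the anti-Hermitian matrices and is a submersion wherever $u$ has rank $k$. So the measure $\lambda$ on its zero set is well defined.

\begin{lemma}\label{lem:lambda}
In the coordinates \eqref{polar}, with Haar measures $\dd Q$ and $\dd O$,
\begin{equation}\label{lambdapolar}
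\dd\lambda\ \propto\ |\Delta(a)|^\beta\prod_ia_i^{\beta(N-2k+1)/2-1}\,\dd a\,\dd h\,\dd v\,\dd Q\,\dd O .
\end{equation}
For every invertible $T$, the map $(u,w)\mapsto(T^{-1}w,T^\dagger u)$ preserves $\lambda$.
\end{lemma}

\begin{proof}
Fix $u$ as in \eqref{polar}. An arbitrary $w$ can be written as in \eqref{polar} with $h$ replaced by $h+h_-$, where $h_-$ is anti-Hermitian. Then
\[
\dd w\propto\prod_ia_i^{-\beta k/2}\,\dd h\,\dd h_-\,\dd v,\qquad u^\dagger w-w^\dagger u=2Oh_-O^\dagger.
\]
The delta function sets $h_-=0$, and the singular value decomposition of $u$ gives \eqref{lambdapolar}. In particular, $w$ has rank $k$ almost everywhere for $\lambda$. The map in the second statement is linear, preserves Lebesgue measure and changes the sign of $u^\dagger w-w^\dagger u$. Hence it preserves $\lambda$.
\end{proof}

\section{Fourier identities and derivation of (\ref{rhohat})}\label{appB}

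The following identities are classical, see \cite{GRy}. The first is understood in the sense of tempered distributions. In \eqref{F3} we assume $|\vartheta|<3\pi/2$ and write $\zeta=\cosh(x/3)$.
\begin{gather}
\widehat{\bigl(\log|\sinh\tfrac x2|\bigr)''}=\pi\xi\coth\pi\xi,\qquad
\widehat{\bigl(\log\cosh\tfrac x2\bigr)''}=\frac{\pi\xi}{\sinh\pi\xi},\label{F1}\\
\widehat{\sech^m}(\xi)=\frac{2^{m-1}}{\Gamma(m)}\,\Gamma\Bigl(\frac{m+\ii\xi}2\Bigr)\Gamma\Bigl(\frac{m-\ii\xi}2\Bigr),\qquad
\widehat{\sech}(\xi)=\frac\pi{\cosh(\pi\xi/2)},\label{F2}\\
P_\vartheta(x):=\frac1{2\pi}\int_\R\frac{\cosh\vartheta\xi}{\cosh(3\pi\xi/2)}\,e^{\ii\xi x}\,\dd\xi=\frac{\zeta\cos(\vartheta/3)}{3\pi\bigl(\zeta^2-\sin^2(\vartheta/3)\bigr)},\label{F3}\\
\log|t+\ii\varepsilon|=\int_0^\infty\bigl(e^{-\xi}-e^{-\varepsilon\xi}\cos t\xi\bigr)\frac{\dd\xi}\xi,\label{F4}\\
\int_0^\infty\frac{\sinh(x/3)}{\sinh x}\,\dd x=\frac\pi2\tan\frac\pi6=\frac\pi{2\sqrt3}.\label{F5}
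\end{gather}
Since $2\cosh\pi\xi-1=\cosh(3\pi\xi/2)/\cosh(\pi\xi/2)$, the right-hand side of \eqref{rhohat} equals
\[
\frac{2\cosh(\pi\xi/2)+\frac32\tau^2\xi\sinh\pi\xi}{\cosh(3\pi\xi/2)}.
\]
By \eqref{F3}, its inverse Fourier transform is
\[
2P_{\pi/2}+\frac32\tau^2\,\partial_\vartheta P_\vartheta\Big|_{\vartheta=\pi}
=\frac\zeta{\sqrt3\,\pi}\left[\frac1{\zeta^2-\frac14}+\frac{\tau^2}4\,\frac{\frac54-\zeta^2}{(\zeta^2-\frac34)^2}\right].
\]
This is \eqref{rho}, because $(\frac54-\zeta^2)(\zeta^2-\frac14)=\frac14-(\zeta^2-\frac34)^2$.

\end{document}
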